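\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\def\C{{\bf C}}\def\R{{\bf R}}\def\Z{{\bf Z}}\def\PP{{\bf P}}\def\TT{{\bf T}}
\def\M{{\cal M}}\def\O{{\cal O}}\def\B{{\cal B}}\def\W{{\cal W}}
\def\P{{\cal P}}\def\SS{{\cal S}}\def\G{{\cal G}}\def\T{{\cal T}}
\def\Log{\mathop{\rm Log}}
\newcommand{\head}[2]{\vspace{0.3in}\noindent\S#1. {\bf #2}.\par\nopagebreak\medskip}
\newcommand{\pf}{\noindent{\bf Proof}. }
\newcommand{\QED}{\nopagebreak\begin{flushright}Q.E.D.\end{flushright}}
\newcommand{\step}[1]{\medskip\underline{Step #1}. }
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\bf JACOBI INVERSION, NORMAL FUNCTIONS, AND}
\bigskip
\centerline{\bf CALABI-YAU THREEFOLDS}

\head{0}{Introduction}

We prove that on a family of Calabi-Yau threefolds every normal function is locally a limit of normal functions of algebraic cycles. The only assumption is that the Kodaira-Spencer map be injective. Each point of the base then has a neighborhood on which any holomorphic section of the relative intermediate Jacobian satisfying Griffiths' differential equation can be approximated, uniformly on compact sets, by Abel-Jacobi images of families of $1$-cycles (Theorem 1). This is an approximate form, with parameters, of Jacobi inversion. The exact form is false for these threefolds.

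Donagi and Markman [DM] showed that the normal functions of a complete family are the Legendrian sections of a contact structure. They depend on an arbitrary function of $h^{2,1}$ variables, and only countably many of them come from cycles. In [DM,\S3] it is asked whether the integrable system determines which these are, and what their infinitesimal invariants contain. Our theorem answers the first question up to closure: the closure is everything. In particular, the infinitesimal invariants of cycles are dense in the Koszul cohomology group in which they lie, and Griffiths' equation is the only differential equation that all cycles obey.

The closest earlier results are about the size of the Abel-Jacobi image of a very general threefold. It has infinite rank for the quintic by Clemens [C1], and for every non-rigid family by Voisin [V1,V2]. Chen and Lewis [CL] showed that for the quintic it is dense in the intermediate Jacobian. To our knowledge it was not known even whether the infinitesimal invariants of cycles span their group.

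Like Voisin, we obtain cycles from Noether-Lefschetz loci of surfaces, and we use her description of these as critical loci of chain integrals, given in [C2,\S9]. Surfaces with many nodes also appear in her arguments, cf.\ [V3]. The new point is to make the surfaces so singular that the critical values can be computed. In \S1 we show that a large multiple of a vanishing cycle pins a surface to the locus where a singular point persists. In \S2 and \S3 we construct surfaces on which all but two moduli can be pinned in this way. The remaining two-variable problem is solved explicitly in \S4, and its solutions generate all holomorphic functions.

The theorem is local on the base, and it does not decide whether a given normal function is exactly algebraic. We return to this at the end.

\head{1}{Potentials}

In this section we state the theorem and reduce it to the study of critical values of certain local integrals.

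As in [DM], a Calabi-Yau threefold $X$ is a compact K\"ahler threefold with $\omega_X\approx\O_X$ and $H^0(\Omega^1_X)=H^0(\Omega^2_X)=0$. It is projective, and its line bundles extend to nearby deformations. Let $X_t$, $t\in\M$, be a family of these over a complex manifold, and $s=s_t$ a holomorphically varying non-zero $3$-form, defined near a point $0\in\M$. The intermediate Jacobian is $J(X_t)=(F^2H^3)^*/H_3(X_t,\Z)$. Over a polydisc, a holomorphic section $\nu$ lifts to a section $\tilde\nu$ of $(F^2H^3)^*$. It is a {\it normal function} if
\begin{equation}\label{nf}
d\bigl(\tilde\nu(s)\bigr)=\tilde\nu(\nabla s).
\end{equation}
The Abel-Jacobi image of a holomorphic family of null-homologous $1$-cycles satisfies this equation [G]. We call a normal function {\it algebraic} if each of its values is the Abel-Jacobi image of a $1$-cycle.

\begin{thm}{\rm({\bf Approximate Jacobi inversion})}
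Suppose that the Kodaira-Spencer map of the family is injective at $0$. If $U$ is a sufficiently small polydisc around $0$, then every normal function on $U$ is a limit, uniformly on compact subsets, of algebraic normal functions on $U$.
\end{thm}

When the family is complete, $s$ and its first derivatives form a frame of $F^2H^3$. By (\ref{nf}) a normal function is then determined by its {\it potential} $W=\tilde\nu(s)$, which can be any holomorphic function. We write $\nu=\nu_W$.

In general, by unobstructedness (cf.\ [DM,\S2]), $\M$ is locally a coordinate subspace $t'=0$ in the base of a complete family. A normal function on $\M$ is the restriction of the one with potential $\tilde\nu(s)+\sum t'_j\,\tilde\nu(\nabla_{\partial/\partial t'_j}s)$. So we assume from now on that the family is complete. Let
$$\W\subset\O(U)$$
be the closure of the group of potentials of algebraic normal functions. We have to show that $\W=\O(U)$.

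\begin{lem}
Let $W\in\O(U)$. Suppose that for every $t\in U$ there is a $3$-chain $\Gamma$ in $X_t$, bounded by an algebraic cycle, with $W(t)=\int_\Gamma s_t$. Then $\nu_W$ is algebraic. In fact, its pullback under some proper surjective map $\B\to U$ is the Abel-Jacobi image of a family of cycles over $\B$.
\end{lem}

\pf Pairs of homologous effective $1$-cycles in the fibers are parametrized by countably many manifolds $\B'$, proper over $U$. Cover these by countably many balls. On each ball the Abel-Jacobi map has countably many lifts, and for each lift the locus where its value on $s$ equals $W$ is analytic. The images of these loci cover $U$. By Sard's theorem, one of them contains a local holomorphic section of $\B'\to U$. Along this section the Abel-Jacobi map is a normal function with potential $W$, so it equals $\nu_W$. Hence the closed analytic subset of $\B'$ on which the Abel-Jacobi map equals $\nu_W$ has an image with non-empty interior. This image is analytic, so it is $U$. Take for $\B$ a resolution of that subset.
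\QED

Let $L$ be an ample line bundle on the family, and $\P\to\M$ the bundle of linear systems $|L|$. Let $\Sigma=\{P=0\}\subset X_0$ be a surface in $|L|$ with a singular point of type $A_n$. Near this point there are coordinates $v_1,v_2,w$, depending holomorphically on a point of $\P$ near $\Sigma$, in which the surfaces are
$$v_1v_2=\varphi(w):=w^{n+1}+a_{n-1}w^{n-1}+\cdots+a_0=\prod_{l=0}^n(w-w_l).$$
The $a_j$ are holomorphic functions on $\P$. Their differentials in a fiber direction $Q\in H^0(L)$ give the class of $Q$ in the Tjurina algebra $\C[w]/(w^n)$. We say that several such points {\it impose independent conditions} if $H^0(L)$ maps onto the sum of their Tjurina algebras.

Let $\Gamma_l$ be the $3$-chain swept out by the discs $\{|v_1|=|v_2|,\ v_1v_2\in[0,1]\cdot\varphi(w)\}$ as $w$ runs from $0$ to $w_l$. If $\rho\in\Z^{n+1}$ has sum zero, then $\sum\rho_l\Gamma_l$ is bounded by a vanishing cycle $\lambda_\rho$ on the surface. Integrating over the discs first, we find its {\it period}:
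\begin{equation}\label{per}
\Phi_\rho:=\sum_l\rho_l\int_{\Gamma_l}s=\sum_l\rho_l\int_0^{w_l}K(\varphi(w),w)\,dw .
\end{equation}
Here $K(z,w)$ is holomorphic in all variables and parameters, $K(0,w)=0$, and $\partial K/\partial z\neq0$. The period is holomorphic on the {\it root cover} of $\P$, where the roots $w_l$ are labelled. So are its derivatives with respect to coordinates on $\P$, because the integrand vanishes at the roots.

Suppose that the $a_j$ are part of a coordinate system, and put $|w|=\max|w_l|$. Then
\begin{equation}\label{der}
\frac{\partial\Phi_\rho}{\partial a_j}=\frac{\kappa}{j+1}\sum_l\rho_lw_l^{j+1}+O(|w|^{j+2}),
\end{equation}
where $\kappa$ is a nowhere vanishing function of the other coordinates. The period itself, and its derivatives in the other coordinates, are $O(|w|^{n+2})$.

\begin{lem}
Let $\Phi$ be a sum of periods (\ref{per}), attached to one or more singular points. If at some point of the root cover the derivatives of $\Phi$ along the fiber of $\P$ all vanish, then the value of $\Phi$ there is the integral of $s$ over a chain bounded by an algebraic cycle.
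\end{lem}

\pf Let $\Sigma'=\{P'=0\}$ be the corresponding surface, and $\lambda$ the sum of the vanishing cycles. By Stokes' theorem the derivative of $\Phi$ in the direction $Q$ is $\pm\int_\lambda{\rm Res}(Qs/P')$. This holds when the roots are distinct, and in general by continuity.

Let $\widetilde\Sigma$ be a resolution of $\Sigma'_{red}$. The cycle $\lambda$ meets only smooth points and points of type $A$, so it lifts to $\widetilde\Sigma$. A holomorphic $2$-form on $\widetilde\Sigma$ gives a section of $\omega_{\Sigma'}=L|_{\Sigma'}$. Since $H^1(\O_{X_t})=0$, it is of the form ${\rm Res}(Qs/P')$. So the class of $\lambda$ has type $(1,1)$, and by Lefschetz' theorem $\lambda$ is homologous on $\widetilde\Sigma$ to a divisor. Adding this homology to our chain does not change the integral, as $s$ vanishes on $\widetilde\Sigma$.
\QED

Note that nothing is assumed about the other singularities of the surface.

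\begin{lem}{\rm({\bf Pinning})}
Let points of types $A_{n_1},\dots,A_{n_h}$ on $\Sigma$ impose independent conditions, and let $\SS\subset\P$ be the germ of submanifold where their coefficients $a^{(i)}_j$ all vanish. Let $\Phi$ be a sum of periods attached to other singular points. Let $\sigma$ be a section of $\SS$ over a neighborhood of $\overline U$, lying in a fixed small neighborhood of $\Sigma$, along which $\Phi$ has a branch with distinct roots. If $\sigma(t)$ is a non-degenerate critical point of $\Phi|_{\SS_t}$ for every $t$, then
$$n_1!\cdots n_h!\cdot\Phi\circ\sigma\in\W .$$
\end{lem}

\pf Complete the $a^{(i)}_j$ to fiber coordinates $(a,\tau)$ on $\P$. Take $\rho^{(i)}=(n_i,-1,\dots,-1)$, and for a large integer $m$ put
$$\Phi_m=\Phi+m\sum_i\Phi_{\rho^{(i)}}.$$
Substitute $w^{(i)}_l=m^{-1/n_i}\hat w^{(i)}_l$. By (\ref{der}) and the estimate following it, we have $\Phi_m\to\Phi$, $\partial\Phi_m/\partial\tau\to\partial\Phi/\partial\tau$, and
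$$m^{(j+1)/n_i-1}\,\frac{\partial\Phi_m}{\partial a^{(i)}_j}\ \longrightarrow\
\frac{\kappa_i}{j+1}\sum_l\rho^{(i)}_l\bigl(\hat w^{(i)}_l\bigr)^{j+1}+\delta_{j,n_i-1}\frac{\partial\Phi}{\partial a^{(i)}_j}.$$
The convergence is uniform for bounded $\hat w$, and the limits are evaluated at $a=0$.

The forms $\sum_l\rho_l\hat w_l^{\,j}$, $1\le j\le n$, have no common zero other than $0$ on the hyperplane $\sum\hat w_l=0$. Indeed, by Vandermonde the sum of the $\rho_l$ over each group of equal roots would vanish, so there is only one group. Thus, for $\tau$ near $\sigma(t)$, the limit equations have $e=\prod n_i!$ solutions, counted with multiplicity. These are bounded, and all have $\tau=\sigma(t)$.

By Rouch\'e's theorem, for large $m$ the nearby critical points of $\Phi_m$ form a finite flat cover of $U$ of degree $e$. The trace of $\Phi_m$ on this cover is holomorphic on $U$. It is the potential of an algebraic normal function by Lemmas 2 and 1, and it tends to $e\cdot\Phi\circ\sigma$.
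\QED

\head{2}{Segre's construction}

We now prepare surfaces in $\PP^3$ whose singular points leave very few deformations, even after pullback by a finite map. They come from a classical construction of B.\ Segre [S], cf.\ [Ca,\S3]. The way we use it was suggested by the rigidity of Hirzebruch-Kummer coverings, cf.\ [BC].

Let $G$ be a surface of degree $n\ge2$ with at most nodes. We use the same letter for its equation. A set $Z$ of nodes is {\it polar} if the forms of degree $n-1$ vanishing on $Z$ are just the linear combinations of the four partials of $G$. If $n>2$, no form of degree $n-2$ vanishes on a polar set. Otherwise it would divide all the partials.

Take four general tangent planes of $G$ as the coordinate planes $y_i=0$. Their points of contact $q_i$ lie on no edge of the tetrahedron. At $q_i$ the surface has a local equation $y_i=v_1v_2$, and elsewhere it is transversal to the tetrahedron. For $k\ge2$, put $y_i=x_i^k$ and
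$$F=G(x_0^k,\dots,x_3^k)\in S:=\C[x_0,\dots,x_3].$$
The singular points of $F$ are $k^3$ nodes over each node $z$ of $G$, and $k^2$ points of type $A_{k-1}$ over each $q_i$. Their Tjurina schemes are defined by $I_zS$ and by $(I_{q_i},x_i^{k-1})S$, where $I_z\subset\C[y]$ denotes the ideal of a point.

\begin{lem}
Let $n>2$ and let $Z$ be polar. Let $E$ be a graded free $S$-module with a basis $e_j$ of degrees $d_j$, where $e_0=1$ has degree $0$ and $0<d_j\le4$ for $j>0$. Suppose that $Q\in E$ has degree $nk$ or $nk-1$, and lies in $I_zE$ for all $z\in Z$ and in $(I_{q_i},x_i^{k-1})E$ for all $i$. Then
$$Q=G'(x^k)+\sum_i\xi_i\,\frac{\partial F}{\partial x_i},\qquad \xi_i\in E,$$
where $G'$ is zero or a form of degree $n$ vanishing on $Z$ and at the $q_i$.
\end{lem}

\pf Write uniquely
\begin{equation}\label{dec}
Q=\sum e_j\,x^\alpha\,Q_{j\alpha}(y),\qquad 0\le\alpha_i\le k-1.
\end{equation}
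The conditions say that $Q_{j\alpha}$ vanishes on $Z$, and at $q_i$ unless $\alpha_i=k-1$. A term with $\deg Q_{j\alpha}=n$ has $j=0$ and $\alpha=0$, and gives $G'$. Terms with $\deg Q_{j\alpha}\le n-2$ vanish. In degree $n-1$ we have $Q_{j\alpha}=\sum c_i\partial_iG$. The only partial which is non-zero at $q_i$ is $\partial_iG$, so $c_i=0$ unless $\alpha_i=k-1$. Finally, $kx_i^{k-1}(\partial_iG)(x^k)=\partial F/\partial x_i$.
\QED

\begin{lem}
There are a nodal octic $G_0$, a polar set $Z$ of $116$ of its nodes, and a further node $z_*$, such that:
\begin{itemize}
\item[\rm(a)] $Z\cup\{z_*\}$ imposes independent conditions on octics;
\item[\rm(b)] an octic singular at every point of $Z$ is a multiple of $G_0$;
\item[\rm(c)] there is a relation $\sum_{z\in Z}c_zA(z)=0$, valid for all sextics $A$, in which no $c_z$ is zero.
\end{itemize}
\end{lem}

\pf Apply the construction with $k=2$ to a smooth quadric, with $Z$ empty. We get a quartic with $16$ nodes. They form a polar set, by the proof of Lemma 4 with $E=S$ in degree $3$. (The only new terms have $|\alpha|=3$ and a constant coefficient, which must vanish at one of the $q_i$.) Applying the construction again with $k=2$, we get an octic $G_0$ with $144$ nodes, and these form a polar set by Lemma 4. They impose $120-4=116$ conditions on septics, so we can select a polar subset $Z$ of that size. The Hilbert function of a finite set increases strictly until it reaches the number of points. This gives $z_*$ and (a).

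For (b), the partials of such an octic $G'$ vanish on $Z$, so $\nabla G'=A\nabla G_0$ for a constant matrix $A$. Then $A\cdot{\rm Hess}(G_0)$ is symmetric. At a node $z$ the Hessian has kernel $\C z$, so $z$ is an eigenvector of $A^T$. If $A$ were not a scalar, $Z$ would lie on two planes, hence on a sextic. So $A$ is a scalar.

If (c) failed, some $z\in Z$ would occur in no relation, and a non-zero sextic would vanish on $Z\setminus\{z\}$. Its products with the linear forms through $z$ would be three independent combinations of the partials. Then $G_0$ would be singular along a curve.
\QED

Fix a general tetrahedron of tangent planes to $G_0$, scaled so that $z_*=(1,1,1,1)$. The linear multiples of the $\partial_iG_0$ vanish at all nodes and separate the $q_i$. So $Z$, $z_*$ and the $q_i$ impose independent conditions on octics. It follows that the octics near $G_0$ which keep the nodes $Z$ and the four tangencies form a manifold. Its tangent space consists of the forms $G'$ of Lemma 4, modulo $G_0$.

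The diagonal torus acts locally on this manifold. Let $\G$ be the slice on which the affine equation $G(1,y_1,y_2,y_3)$ has a critical point at $z_*$, and let $u$ be the critical value. Then $du\ne0$ on $\G$. We keep the letters $Z$ and $q_i$ for the moving points. By semicontinuity, Lemmas 4 and 5(c) remain valid for $G\in\G$.

We shall have to give up the nodes of $F$ in the sector
$$N=\{x:\ x_0x_1x_2x_3\neq0,\ \ |\arg(x_i/x_0)|\le10^{-3}\ \mbox{for } i=1,2,3\}.$$

\begin{lem}
Let $G\in\G$, let $k$ be large, and let $Q\in S$ have degree $m$, with $8k-4\le m\le8k$. If $Q$ vanishes at the nodes of $F$ over $Z$ which lie outside $N$, then it vanishes at all nodes over $Z$.
\end{lem}

\pf Expand $Q$ as in (\ref{dec}). If $|\alpha|=m-6k$, then $Q_\alpha$ is a sextic, and $Q_\alpha(z)$ is the average of $x^{-\alpha}Q(x)$ over the nodes $x$ above $z$. (We normalize $x_0=y_0=1$.) So Lemma 5(c) gives
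$$\sum_{x\in N}c_{x^k}\,Q(x)\,x_1^{-\alpha_1}x_2^{-\alpha_2}x_3^{-\alpha_3}=0,$$
the sum being over the nodes above $Z$. Here $\alpha_1,\alpha_2,\alpha_3$ may run independently over the integers in $[k/2,5k/8]$. On the nodes in the sum, each $x_i$ takes at most $116(10^{-3}k/\pi+1)<k/8-1$ values. By Vandermonde, every term vanishes.
\QED

\head{3}{Branch surfaces}

We pull $F$ back by a projection $X_t\to\PP^3$. The moduli of the projection, and those of $G$, will be removed by making the branch surface pass through nodes of $F$.

Let $H$ be a sufficiently high power of an ample line bundle, and $\pi_0:X_0\to\PP^3$ the finite map given by four general sections. The singular members of this web, with their singular points, form an irreducible surface by Bertini, and the general one has a single node. It follows that the branch surface $B=\{b=0\}$ is irreducible, and that over its general point $\pi_0$ has one simple fold and no other ramification. Put $\beta=\deg b$.

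Let $\Pi$ be the manifold of pairs $(t,\pi)$ near $(0,\pi_0)$, with $\pi\in\PP(H^0(X_t,H)^4)$. The discriminant $b$ depends holomorphically on $\Pi$. For a tangent vector $\delta$ to $\Pi$ at $(0,\pi_0)$ we have
\begin{equation}\label{rie}
\delta b\in\C\, b\quad\Longrightarrow\quad\delta=0 .
\end{equation}
Indeed, $\delta$ defines a section of $\pi_0^*T_{\PP^3}/T_{X_0}$. This sheaf is pure, supported on the ramification divisor, and the value of the section at a general point is the normal displacement of $B$. If it vanishes, the first order deformation of $(X_0,\pi_0)$ is trivial. Then $\delta=0$, since the Kodaira-Spencer map is injective and $H^0(T_{X_0})=0$.

As $k\to\infty$, the nodes of $F$ approach the torus $\TT=\{|x_0|=\cdots=|x_3|\}$. The points over $q_i$ approach the $2$-torus $\TT_i$ on which $x_i=0$ and the other coordinates have equal absolute values. We work in the chart $x_0=1$. For $\xi\in B\cap\TT$, let
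$$\ell_\xi(\omega)=\sum_{i=1}^3\omega_i\,(x_i\partial_ib)(\xi),\qquad\omega\in\C^3,$$
be the equation of the tangent plane of $B$ in logarithmic coordinates.

\begin{lem}
The coordinates on the target of $\pi_0$ can be chosen so that:
\begin{itemize}
\item[\rm(a)] over a neighborhood of the polydisc $|x_i|\le1$, the map $\pi_0$ is a disjoint union of one simple fold and at least one unramified sheet;
\item[\rm(b)] $B$ misses the four $\TT_i$, and $B\cap\TT$ lies in the interior of $N$;
\item[\rm(c)] $B\cap\TT$ contains a real analytic arc $C$, along which $\ell_\xi(i\R^3)=\C$ and the plane $\ell_\xi=0$ is not tangent to the tangent cone of $G_0$, taken in logarithmic coordinates, at any point of $Z\cup\{z_*\}$;
\item[\rm(d)] every form of degree $\beta$ vanishing on $C$ is a multiple of $b$, and $\ell_\xi(2\pi i\Z^3)$ is dense in $\C$ for all but countably many $\xi\in C$.
\end{itemize}
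\end{lem}

\pf Choose positive $\mu_1,\mu_2,\mu_3$ so that $\sum\mu_i\omega_i=0$ is tangent to none of the cones in (c). If $\mu_0$ is slightly less than $\mu_1+\mu_2+\mu_3$, the plane $\sum\mu_ix_i=\mu_0$ misses $\TT_1,\TT_2,\TT_3$. It meets $\TT$ transversally, in a small oval near $(1,1,1)$.

Center a general affine chart at a general point of $B$. Take linear coordinates $v_1,v_2,v_3$ in which the tangent plane of $B$ is $v_3=0$ and the point at infinity on the $v_1$-axis is not on $B$. Put
$$\mu_1x_1=\epsilon v_1+v_2,\qquad\mu_2x_2=\epsilon v_1-v_2+v_3,\qquad\mu_3x_3=-2\epsilon v_1 .$$
For small $\epsilon$ the torus $\TT_0$ is close to that point at infinity, so it misses $B$. Now magnify the chart and translate it, which does not change $\TT_0$. In this way we can make $B$ as close as we wish, on a neighborhood of the polydisc, to the plane $\sum\mu_ix_i=\mu_0$. This gives (a), (b) and (c), which persist under small changes of coordinates.

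On $\TT$ we have $\bar x_i=1/x_i$. So $C$ also lies on the image $B^*$ of the conjugate surface $\overline B$ under the Cremona map $x_i\mapsto1/x_i$. A change of coordinates $g$ acts on $B$ by $g$ and on $\overline B$ by $\bar g$. The pairs $(g,\bar g)$, for $g$ in any open set, include very general points of $GL_4\times GL_4$. We may therefore assume that $B^*$ is irreducible of degree $3\beta$, that no non-trivial Laurent monomial is constant on it, and that $B$ is a very general translate with respect to $B^*$.

The triples $(g,p,p')$, with $p\ne p'$ in $B^*\cap gB$, form an irreducible variety, because $GL_4$ is doubly transitive with connected stabilizers. Hence monodromy is transitive on the components of the square of the curve $B\cap B^*$. It follows that this curve is irreducible, and that no non-trivial monomial is constant on it. It is reduced by [K]. So the ideal of $C$ is generated by $b$ and a form of degree $3\beta$, which gives the first half of (d).

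The group $\ell_\xi(2\pi i\Z^3)$ is dense unless the kernel of $\ell_\xi$ on $i\R^3$, which is the tangent line of $C$, lies in a rational plane. For a given plane this happens only at isolated points, since the corresponding monomial is not constant on $C$.
\QED

Put $\T=\Pi\times\G$, and let $r$ be its relative dimension over $\M$. For each $k$, let $L=H^{8k}$ and map $\T$ to $\P$ by $(t,\pi,G)\mapsto\pi^{-1}(F)$.

\begin{thm}
For every large $k$ there is a germ of submanifold $\T'\subset\T$, at a point $(0,\pi,G)$ with $\pi=\pi_0+O(1/k)$ and $G$ singular at $z_*$, with the following properties. Put $\Sigma=\pi^{-1}(F)$.
\begin{itemize}
\item[\rm(a)] There are coordinates $(t,u,c)$ on $\T'$, where $u$ is the function of \S2 times a unit, such that near one point of $\Sigma$ over $z_*$ the surfaces are
\begin{equation}\label{a3}
v_1v_2=(w^2-c)^2-u .
\end{equation}
\item[\rm(b)] $\T'$ maps isomorphically onto the locus $\SS$ of Lemma 3, for some set of singular points of type $A$ on $\Sigma$ which impose independent conditions. None of these lies over $z_*$.
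\end{itemize}
\end{thm}

\pf

\step{I} For $z\in Z\cup\{z_*\}$ and $\xi\in C$, define a covector on the fiber $\T_0$ at $(\pi_0,G_0)$ by
$$\theta_{z,\xi}=\delta b(\xi)+\ell_\xi(\delta\Log z).$$
Here $\Log z\in\C^3$ is a branch of the logarithm of the affine coordinates of $z$. We claim that the $\theta_{z,\xi}$ with $z\in Z$ span the cotangent space.

Suppose that they all kill $(\delta\pi,\delta G)$. Let $V_z$ be the vector field $\sum(\delta\Log z)_i\,x_i\partial_i$. The form $\delta b+V_z(b)$ vanishes on $C$, so by Lemma 7(d) and (\ref{rie}), $\delta\pi$ is induced by $V_z$. Hence $\delta\Log z$ is the same for all $z\in Z$. After correcting $\delta G$ by this infinitesimal element of the torus, the nodes do not move, so the corrected form is singular on $Z$. By Lemma 5(b), $\delta G$ is tangent to the torus orbit. Since $\G$ is a slice, $\delta G=0$, and then $\delta\pi=0$.

The covectors $du$ and $\theta_{z_*,\xi}=\delta b(\xi)$ are independent. So there is a basis
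$$du,\ \theta_{z_1,\xi_1},\ \dots,\ \theta_{z_{r-1},\xi_{r-1}},$$
with $z_1=z_*$ and the other $z_j$ in $Z$. We can take the $\xi_j$ distinct, and such that each $\ell_{\xi_j}(2\pi i\Z^3)$ is dense.

\step{II} The critical points of $F$ over $z_j$ are
$$p_j=\xi_j\exp(\omega_j/k),\qquad\omega_j\in\Log z_j-k\Log\xi_j+2\pi i\Z^3 .$$
Fix a small $\epsilon>0$. By density, and by compactness of $i\R^3/2\pi i\Z^3$, we can choose these points so that the values $\omega^0_j$ of $\omega_j$ at $G_0$ are bounded independently of $k$ and satisfy $|\ell_{\xi_j}(\omega_j^0)|<\epsilon$. Writing $\pi=\pi_0+\pi'/k$, we get
$$k\,b(p_j)=\delta_{\pi'}b(\xi_j)+\ell_{\xi_j}\bigl(\Log z_j(G)-\Log z_j(G_0)\bigr)+\ell_{\xi_j}(\omega^0_j)+O(1/k),$$
uniformly for $(\pi',G)$ near $(0,G_0)$. The first two terms do not depend on $k$. By Step I they form, together with $u$, a coordinate system centered at $(0,G_0)$. So for small $\epsilon$ and large $k$ the equations
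$$u=b(p_1)=\cdots=b(p_{r-1})=0$$
have a transversal solution $(\pi,G)$ in $\T_0$, with $G$ as close to $G_0$ as we wish. Define $\T'$ by $b(p_2)=\cdots=b(p_{r-1})=0$.

By Lemma 7(c), the restriction of $F$ to the branch surface has a non-degenerate critical point at $p_j$. The Morse lemma with parameters therefore puts $F$ in the form $v_1v_2=(b-c_j)^2-u_j$ near $p_j$. On the fold over $p_j$ we have $b=w^2$. For $j=1$ this gives (a). For $j\geq2$ we have $u_j=0$ identically on $\T$, and $c_j=b(p_j)$. So the fold point is of type $A_3$, and the class in its Tjurina algebra of a tangent vector to $\T_0$ is $-2w^2\,\delta b(p_j)$.

\step{III} Consider the following singular points of $\Sigma$:
\begin{itemize}
\item[(i)] all points over the $A_{k-1}$ points of $F$;
\item[(ii)] all points over the nodes of $F$ which lie above $Z$ and outside $N$;
\item[(iii)] the fold points over $p_2,\dots,p_{r-1}$.
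\end{itemize}
By Lemma 7(b), $\pi$ is unramified at the points (i) and (ii) when $k$ is large. All three kinds persist along $\T'$.

The ring $E=\bigoplus_mH^0(X_0,H^m)$ is a free $S$-module by Horrocks' criterion, since no power of $H$ has cohomology in degree $1$ or $2$. Its generators have degree at most $4$ because $H^3(H)=0$, and only one of them has degree $0$. By (\ref{dec}), the quotients $E/I_zE$ and $E/(I_{q_i},x_i^{k-1})E$ are free over a polynomial ring in one variable, with generators of degree at most $4k$. So in degree $8k$ they are the spaces of sections of $L$ on the corresponding schemes.

Suppose that $Q\in H^0(L)$ vanishes in the Tjurina algebras of all the points (i)--(iii). By Lemma 6, applied to the coefficients of the $e_j$, it vanishes over every node above $Z$. By Lemma 4 it is tangent to the image of $\T_0$. (The torus directions of $G'$ are absorbed in the $\xi_i$.) By (iii) it is tangent to the image of $\T'_0$. Thus these conditions cut out a tangent space of dimension at most two in $|L|$. On the other hand, (\ref{a3}) shows that $\T'\to\P$ is an immersion.

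The conditions (i) are independent. They are values at the four $q_i$ of the forms $Q_{j\alpha}$, which have degree at least $4$. They remain independent when (iii) is added. To see this, let $A(y)$ be a quartic vanishing at the $q_i$ but at no point of $Z$. The sections $A(x^k)E_{4k}$ satisfy (i), and for large $k$ they map onto the algebras (iii), whose total length is $3(r-2)$.

Each point (ii) imposes a single condition. So we can add some of them to obtain an independent set with the same span as all of (i)--(iii). The resulting manifold $\SS$ has relative dimension at most two and contains the image of $\T'$. This proves (b).
\QED

\head{4}{Approximation}

\noindent{\bf Proof of Theorem 1}. Take $\T'$ as in Theorem 2. Fix one unramified sheet over the polydisc of Lemma 7(a), and write on it
$$s=g\cdot\frac{dx_1\,dx_2\,dx_3}{x_1x_2x_3},\qquad g=g(x;t,\pi).$$
The points $\zeta$ over $z_*$ are those whose affine coordinates are $k$-th roots of unity. Each gives a node of $\Sigma$ on this sheet. Let $g_\zeta(t)$ be the value of $g$ at $\zeta$, taken at the point $(t,0,0)$ of $\T'$. Fix one $\zeta_0$, and put $f_\zeta=g_\zeta/g_{\zeta_0}$.

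\step{I} We claim that for large $k$ the $f_\zeta$ include a system of coordinates at $0\in\M$, and that some $f_\zeta(0)$ is not real.

Suppose that the first assertion fails for infinitely many $k$. For each of these there is a unit tangent vector $\delta$ to $\Pi$ at $(0,\pi)$ such that $\delta\log g$, computed at fixed $x$, takes the same value at all $\zeta$. The $\zeta$ become dense in $\TT$, and $\pi\to\pi_0$. In the limit we get a non-zero $\delta$ at $(0,\pi_0)$ with $\delta\log g$ constant on $\TT$. But $\delta\log g$ is a meromorphic function on $X_0$, so it is constant. Near a general fold point, $b=w^2$ and $g$ is a unit divided by $w$. Hence
$$\delta\log g=-\frac{\delta b}{2w^2}+O(1/w).$$
So $\delta b$ vanishes on $B$, contradicting (\ref{rie}).

If the second assertion failed for infinitely many $k$, then $g(x;0,\pi_0)$ would have constant argument on $\TT$. This is impossible, since it is $x_1x_2x_3$ times a function without zeros on the polydisc.

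Fix such a $k$. Choose $U$ so small that the $g_\zeta$ have no zeros on $\overline U$, that the coordinates $t_j$ are uniform limits on $U$ of polynomials in the $f_\zeta$, and that one $f_\zeta$ maps $\overline U$ into a closed disc disjoint from the real axis. We also take it small enough for Lemma 3 to apply to sections of $\T'$ close to $u=c=0$, and for the functions in Step II to be defined near $\overline U$.

\step{II} We compute some periods on $\T'$. Let $\pm w_1,\pm w_2$ be the roots of the right side of (\ref{a3}), and put $D=w_1^2-w_2^2$. Then $c=(w_1^2+w_2^2)/2$ and $u=D^2/4$. Let $\Phi_0$ be the period of the vanishing cycle joining $-w_1$ to $w_1$. We have
$$\int_{-w_1}^{w_1}(w^2-w_1^2)(w^2-w_2^2)\,dw=\frac4{15}\,(4w_1^5-5w_1^3D),$$
so by (\ref{per}),
$$\Phi_0=\gamma_0(t)\,(4w_1^5-5w_1^3D)+O(|w|^6),$$
where $\gamma_0$ has no zeros.

Let $\Phi_\zeta$ be the period of the vanishing cycle of the node $\zeta$. It is $u^{3/2}$ times a holomorphic function on $\T'$. In the coordinates $k\Log(x/\zeta)$, the surface $F$ is the same for all $\zeta$. Orienting these cycles alike, we get
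$$\Phi_\zeta=\gamma_1(t)\,f_\zeta(t)\,D^3+O(|w|^8),$$
where $\gamma_1$ has no zeros and does not depend on $\zeta$.

Let $\mu=(\mu_\zeta)$ be a real vector close to the unit vector at $\zeta_0$, so that $\gamma=\gamma_1\sum\mu_\zeta f_\zeta$ has no zeros on $\overline U$. For a large integer $m$, consider
$$\Phi=\Phi_0+\sum_\zeta\lfloor m\mu_\zeta\rfloor\,\Phi_\zeta .$$
After replacing each $w_i$ by $w_i/m$, the function $m^5\Phi$ converges to
$$\gamma_0\,(4w_1^5-5w_1^3D)+\gamma D^3 .$$
This has a critical point at
$$w_1=\frac{15\gamma_0}{16\gamma},\qquad D=\frac43\,w_1^2,\qquad w_2^2=-\frac13\,w_1^2 .$$
The critical value is $-\frac49\gamma_0w_1^5$, and the Hessian determinant with respect to $(w_1,D)$ is $75\gamma_0^2w_1^4\ne0$. The four roots are distinct there, so $(w_1,D)$ and $(u,c)$ are equivalent local coordinates.

By the implicit function theorem, for large $m$ the function $\Phi$ has a section $\sigma_m$ of non-degenerate critical points over a neighborhood of $\overline U$, and $\sigma_m$ tends to $u=c=0$. By Lemma 3 and Theorem 2(b), $\W$ contains a function $W_m$ such that $m^5W_m$ tends to a non-zero real multiple of $\gamma_0^6\gamma^{-5}$. Since $\W$ is a closed group, it contains the limit of $\lfloor\lambda m^5\rfloor W_m$ for every real $\lambda$. Therefore
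\begin{equation}\label{line}
\R\cdot\gamma_0^6\gamma_1^{-5}\Bigl(\sum_\zeta\mu_\zeta f_\zeta\Bigr)^{-5}\subset\W .
\end{equation}

\step{III} The set $\W$ contains the closed real span of the lines (\ref{line}). So it contains the real multiples of their derivatives of all orders with respect to $\mu$. At the unit vector $\mu$, these derivatives are non-zero real multiples of $\gamma_0^6\gamma_1^{-5}$ times the monomials in the $f_\zeta$. Hence
$$\gamma_0^6\gamma_1^{-5}\cdot\overline{\R[f_\zeta]}\subset\W,$$
where the bar denotes closure in $\O(U)$.

One $f_\zeta$ takes its values in a disc disjoint from the conjugate disc. By Runge's theorem there are polynomials which are close to $i$ on the first disc and to $-i$ on the second. Averaging such a polynomial with its conjugate, we may take its coefficients real. So $\overline{\R[f_\zeta]}$ contains $i$. It then contains all complex polynomials in the $f_\zeta$, hence all polynomials in the $t_j$, and so it is $\O(U)$. As $\gamma_0^6\gamma_1^{-5}$ has no zeros, $\W=\O(U)$.
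\QED

The infinitesimal invariant $\delta\nu$ of Griffiths and Green [G,Gr] lies, by [DM,\S3], in the degree two part $R^2$ of the Jacobian ring of the Yukawa cubic. This is the space of quadrics on $H^{2,1}$ modulo the partials of the cubic.

\begin{cor}
For every Calabi-Yau threefold $X$, the invariants $\delta\nu$ at $X$ of the algebraic normal functions are dense in $R^2$. More generally, for each $n$ their $n$-jets at $X$ are dense in the space of $n$-jets of all normal functions.
\end{cor}

\pf Uniform convergence implies convergence of jets. The class $\delta\nu_W$ depends linearly on the $2$-jet of $W$. When the $1$-jet is zero, it is the class of the Hessian of $W$, which is arbitrary.
\QED

We also recover the theorem of Voisin [V2].

\begin{cor}
If $h^{2,1}>0$, the Abel-Jacobi image of a very general $X_t$ has infinite rank, and so does its Griffiths group.
\end{cor}

\pf The space $\O(U)$ is infinite dimensional. So there are infinitely many potentials of algebraic normal functions which are linearly independent modulo the periods of $s$. Their values stay independent over $\Z$, modulo periods, outside countably many proper analytic subsets. For very general $t$, the Abel-Jacobi map kills algebraically trivial cycles by the Corollary to [DM,Theorem 5].
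\QED

\noindent\underline{Remarks}.

(1) By linkage, every $1$-cycle is rationally equivalent to an effective cycle minus a multiple of $H^2$. So the differences between effective curves and complete intersections are already dense.

(2) A primitive Hodge class on a fourfold fibered in Calabi-Yau threefolds gives a normal function on the base curve. By Theorem 1, it is a limit of algebraic ones near each point where the fibers are smooth and the Kodaira-Spencer map is non-zero. The theorem applies in the same way to the local sections of a family of abelian subvarieties of $J(X_t)$, over a base with injective Kodaira-Spencer map. These are normal functions, and the generalized Hodge conjecture predicts that they are algebraic, cf.\ [DM,\S2].

(3) Some hypothesis on the canonical bundle is necessary. For hypersurfaces of degree at least $6$ in $\PP^4$, the algebraic normal functions of the complete family are torsion [Gr], so their limits are given by real flat classes. In our proof the triviality of $\omega_X$ enters in Lemma 2, where it makes the deformations of a surface match its holomorphic $2$-forms.

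(4) We have no bound on the degrees or genera of the approximating cycles. So the theorem gives no case of the Hodge conjecture, and it says nothing about rational curves, or about the formula for the weights $w_\nu$ sought in [DM,\S3]. It does show that no closed condition on finite jets, in particular none on $\delta\nu$, can separate the normal functions of cycles from the others. Whether the approximation holds on large domains in moduli, where monodromy intervenes, remains open.

\vspace{0.4in}
\centerline{\bf REFERENCES}
\medskip
\begin{list}{}{\setlength{\leftmargin}{45pt}\setlength{\labelwidth}{38pt}}
\item[{[BC]}\hfill] I. Bauer and F. Catanese: {\it Del Pezzo surfaces, rigid line configurations and Hirzebruch-Kummer coverings}, arXiv:1803.02984.
\item[{[C1]}\hfill] H. Clemens: {\it Homological equivalence, modulo algebraic equivalence, is not finitely generated}, Publ. Math. IHES {\bf 58} (1983), 19-38.
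\item[{[C2]}\hfill] H. Clemens: {\it Cohomology and obstructions II: Curves on $K$-trivial threefolds}, with chapters by R. Thomas and C. Voisin, arXiv:math/0206219.
\item[{[Ca]}\hfill] F. Catanese: {\it Kummer quartic surfaces, strict self-duality, and more}, arXiv:2101.10501.
\item[{[CL]}\hfill] X. Chen and J.D. Lewis: {\it Dynamics of special points on intermediate Jacobians}, arXiv:1304.0280.
\item[{[DM]}\hfill] R. Donagi and E. Markman: {\it Cubics, integrable systems, and Calabi-Yau threefolds}, arXiv:alg-geom/9408004.
\item[{[G]}\hfill] P.A. Griffiths: {\it Infinitesimal variations of Hodge structure III: determinantal varieties and the infinitesimal invariant of normal functions}, Compositio Math. {\bf 50} (1983), 267-324.
\item[{[Gr]}\hfill] M. Green: {\it Griffiths' infinitesimal invariant and the Abel-Jacobi map}, J. Diff. Geometry {\bf 29} (1989), 545-555.
\item[{[K]}\hfill] S. Kleiman: {\it The transversality of a general translate}, Compositio Math. {\bf 28} (1974), 287-297.
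\item[{[S]}\hfill] B. Segre: {\it Sul massimo numero di nodi delle superficie algebriche}, Atti Accad. Ligure {\bf 10} (1952), 15-22.
\item[{[V1]}\hfill] C. Voisin: {\it Sur l'application d'Abel-Jacobi des vari\'et\'es de Calabi-Yau de dimension trois}, Ann. Sci. ENS {\bf 27} (1994), 209-226.
\item[{[V2]}\hfill] C. Voisin: {\it The Griffiths group of a general Calabi-Yau threefold is not finitely generated}, Duke Math. J. {\bf 102} (2000), 151-186.
\item[{[V3]}\hfill] C. Voisin: {\it On integral Hodge classes on uniruled or Calabi-Yau threefolds}, arXiv:math/0412279.
\end{list}

\end{document}
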